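\documentclass[11pt]{article}
\usepackage{amsmath, amssymb}

\newcommand{\M}{\overline{\cal M}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\gl}{{\rm gl}}
\newcommand{\tp}{{\rm top}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\title{Universal Equations with Few Descendants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the WDVV equation and Getzler's equation have no analogue in any
higher genus. Every linear relation among boundary strata of $\M_{g,n}$ comes
from relations among strata whose components have genus 0 or 1. Such relations
therefore put no condition on the primary Gromov-Witten potentials of genus at
least 2. We also show that the least level of descendant of a genus-$g$
relation is $\lfloor g/2 \rfloor$ or $\lfloor g/2 \rfloor+1$.
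\end{abstract}

A linear relation among the classes of boundary strata of $\M_{g,n}$ gives a
differential equation for the primary Gromov-Witten potentials
$F_0, F_1, F_2, \ldots$ of every target. We call such a relation {\it pure},
since it contains no $\psi$ or $\kappa$ classes. In genus 0, all pure relations
follow from the relation on $\M_{0,4}$ which gives the WDVV equation
(cf. \cite{Ke}, \cite{KM}). In genus 1, Getzler \cite{Ge1} found a pure
relation on $\M_{1,4}$, and Petersen \cite{Pe} proved that no further relation
is needed. Many universal equations of higher genus have been found since
Getzler's work (see, for example, \cite{Ge2}, \cite{BP}, \cite{KL1},
\cite{KL2}, \cite{LP}, \cite{CJWZ}). However, those which constrain some $F_g$
with $g \geq 2$ all involve descendants. To our knowledge, it has remained open
whether this is necessary, even for $g=2$. The purpose of this paper is to
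answer this question in all genera, and to determine, up to one, how many
descendants are needed.

The question matters because descendants are additional unknowns when
$g \geq 2$. Getzler's equation is an equation for $F_1$ alone once $F_0$ is
known. In contrast, the computation of the genus-2 invariants of
${\mathbb P}^2$ in \cite{BP} has to solve for two descendant series along with
the primary one. One might hope to eliminate the descendants by using more
marked points, strata of higher codimension, or curves of larger arithmetic
genus. Our first result shows that none of these can work. All results in this
paper hold both in the rational Chow ring and in rational cohomology.

\begin{thm} \label{thm:pure}
For all $g$ and $n$, every pure relation on $\M_{g,n}$ is a sum of relations of
the following kind. Take a pure relation on a product of moduli spaces of
stable curves in which all vertices of all dual graphs have genus $0$ or $1$.
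Then glue to each of its terms, in one and the same way, a fixed (possibly
empty) collection of vertices of genus at least $2$.
\end{thm}

The gluing operation is defined in Section~\ref{sec:pure}. For Gromov-Witten
invariants, the theorem has the following meaning.

\begin{cor} \label{cor:free}
The universal equation given by any pure relation remains true when
$F_2, F_3, \ldots$ are replaced by arbitrary formal functions.
\end{cor}

Once descendants are known to be necessary, one can ask how many are required.
Consider a tautological relation on $\M_{g,n}$ with $g \geq 2$. We call it
{\it essential} if its vertices of genus $g$ carry no $\kappa$ classes, and the
terms containing such a vertex do not cancel by genus-0 relations. Its
{\it level} is the largest total degree of the $\psi$ classes at a genus-$g$
vertex, after all cancellations by genus-0 relations have been made. This is
the level of descendant of Kimura and Liu \cite{KL2}, counted on the genus-$g$
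correlators only. Let $d(g)$ be the least level of an essential relation of
genus $g$, with any number of marked points and in any codimension.

\begin{thm} \label{thm:level}
For all $g \geq 2$,
\[ \lfloor g/2 \rfloor \,\, \leq \,\, d(g) \,\, \leq \,\, \lfloor g/2 \rfloor + 1. \]
\end{thm}

The facts which we need are reviewed in Section~\ref{sec:pre}. We prove
Theorem~\ref{thm:pure} in Section~\ref{sec:pure} by showing that a pure
relation can be differentiated with respect to a vertex of genus at least 2.
Theorem~\ref{thm:level} is proved in Section~\ref{sec:level}. In
Section~\ref{sec:compare} we compare these results with earlier work and state
what they leave open.

\section{Preliminaries}
\label{sec:pre}

We work over ${\mathbb C}$. Let $A^*$ denote either the Chow ring or the
cohomology ring, with rational coefficients. The degree of an algebraic class
means its complex codimension.

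It is convenient to allow disconnected curves. Let
$M = \prod_{c} \M_{g_c, N_c}$ be a finite, possibly empty, product of moduli
spaces of stable curves, and set
\[ \chi(M) := \sum_c \, (2g_c-2+|N_c|). \]
A {\it graph for $M$} consists of one stable graph for each factor. We regard
it as a single graph whose connected components are labeled by $c$. A vertex
$v$ has a genus $g(v)$ and a set $H(v)$ of half-edges, which includes the legs
at $v$. A {\it loop} is an edge with both ends at the same vertex. For a graph
$\Gamma$, let
\[ \xi_\Gamma : \M_\Gamma := \prod_v \M_{g(v), H(v)} \longrightarrow M \]
be the gluing map, and put $[\Gamma] := \xi_{\Gamma *} 1$. Let $S(M)$ be the
$\Q$-vector space whose basis is the set of isomorphism classes of graphs for
$M$. The space of pure relations is
\[ K(M) := \{ P \in S(M) \mid [P] = 0 \,\, {\rm in} \,\, A^*(M) \}. \]
Tautological relations are defined in the same way, using graphs whose vertices
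are decorated by monomials in $\psi$ and $\kappa$ classes.

For two graphs $\tau$, $\Gamma$ and a class $\alpha$ on $\M_\Gamma$, the excess
intersection formula of \cite[Appendix A]{GrP} reads
\begin{equation} \label{eqn:excess}
\xi_\tau^* \, \xi_{\Gamma *} \alpha
= \sum_{G} \, (\xi_{G,\tau})_* \Big( \xi_{G,\Gamma}^* \alpha \cdot
  \prod_{\{h,h'\} \,\, {\rm common}} (-\psi_h-\psi_{h'}) \Big).
\end{equation}
The sum is over isomorphism classes of graphs $G$ equipped with contractions
$G \to \tau$ and $G \to \Gamma$ such that no edge is contracted by both. An
edge is {\it common} if it is contracted by neither. The maps $\xi_{G,\tau}$
and $\xi_{G,\Gamma}$ are the corresponding gluing maps.

Let $\E$ be the Hodge bundle and $\lambda_i = c_i(\E)$. As usual, $\kappa_r$ is
the push-forward of $\psi_{n+1}^{r+1}$ from $\M_{g,n+1}$. Under a gluing map,
$\kappa_r$ and $\ch_k(\E)$ with $k \geq 1$ pull back to the sums of the
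corresponding classes at the vertices. In genus $h$ we have $\ch_k(\E)=0$ for
all positive $k \geq 2h$. In genus $g \geq 2$ we have
\[ (2g-1)! \, \ch_{2g-1}(\E) = (-1)^{g-1} \lambda_g \lambda_{g-1} \]
(cf. \cite{F}). In particular, the class $\lambda_g \lambda_{g-1}$ on
$\M_{g,n}$ restricts to zero on every stratum without a vertex of genus $g$.

If $q: \M_{g,k+m} \to \M_{g,k}$ forgets the last $m$ points, the dilaton
equation gives
\begin{equation} \label{eqn:dilaton}
q_* (\psi_{k+1} \cdots \psi_{k+m}) = \prod_{j=0}^{m-1} (2g-2+k+j) \, > \, 0.
\end{equation}
We also use the $\lambda_g \lambda_{g-1}$ formula (cf. \cite{GeP}, \cite{Gi},
\cite{LX}) in the following form, obtained by applying it on $\M_{g,m+1}$. For
$g \geq 2$ and $m \geq 0$, there is a constant $c_{g,m}>0$ such that
\begin{equation} \label{eqn:socle}
\int_{\M_{g,m}} \lambda_g \lambda_{g-1} \, \kappa_r \prod_{j=1}^m \psi_j^{k_j+1}
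= \frac{c_{g,m}}{(2r+1)!! \, \prod_{j} (2k_j+1)!!}
\end{equation}
whenever $r, k_j \geq 0$ and $r+\sum_j k_j = g-2$. The case $m=0$ and the
string equation imply that, for all $k \geq 0$,
\begin{equation} \label{eqn:kappa}
\int_{\M_{g,k}} \lambda_g \lambda_{g-1} \, \kappa_{g-2+k}
= \int_{\M_{g,k+1}} \lambda_g \lambda_{g-1} \, \psi_{k+1}^{g-1+k}
= \int_{\M_{g,1}} \lambda_g \lambda_{g-1} \, \psi_{1}^{g-1} \, > \, 0.
\end{equation}

Finally we recall how relations become equations. Let $X$ be a smooth
projective variety, and let
\[ F_g(t) := \sum_{\beta, \, k} \frac{q^\beta}{k!} \,
   \langle \, t, \ldots, t \, \rangle_{g,k,\beta}, \qquad t \in H^*(X; {\mathbb C}), \]
be its primary potentials. For a graph $\Gamma$, define a tensor $\Phi_\Gamma$
by placing the $|H(v)|$-th derivative of $F_{g(v)}$ at each vertex $v$ and
contracting along the edges with the inverse of the intersection form. The
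usual sign rule applies to odd classes. By the splitting axiom, $\Phi_\Gamma$
depends linearly on the cohomology class $[\Gamma]$ (cf. \cite{Ge1},
\cite{BP}). So each $P=\sum c_\Gamma \Gamma \in K(M)$ gives the universal
equation
\[ \Phi_P := \sum c_\Gamma \Phi_\Gamma = 0. \]
For a relation with $\psi$ classes the same rule applies on the big phase
space, where each $\psi$ class raises the descendant level of the corresponding
insertion by one (cf. \cite{L}).

\section{Relations among boundary strata}
\label{sec:pure}

We first give the precise form of Theorem~\ref{thm:pure}. Call a vertex
{\it large} if its genus is at least 2. Let $\tau$ be a graph for $M$, let $U$
be a set of vertices of $\tau$, and put
\[ M_{\tau,U} := \prod_{v \notin U} \M_{g(v),H(v)}. \]
Substituting graphs for the vertices outside $U$ defines a linear map
\[ \gl_{\tau,U} : S(M_{\tau,U}) \longrightarrow S(M). \]
Since $[\gl_{\tau,U} P] = \xi_{\tau *} (1 \times [P])$, this map sends
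relations to relations. Let $I(M) \subset K(M)$ be the span of all
$\gl_{\tau,U} P$ such that $U$ consists of large vertices and
$P \in K(M_{\tau,U})$ involves no large vertex. Theorem~\ref{thm:pure} is the
case $M=\M_{g,n}$ of the equality
\begin{equation} \label{eqn:main}
K(M) = I(M).
\end{equation}

Fix integers $g \geq 2$ and $\ell \geq 0$. A vertex has {\it type $(g,\ell)$}
if it has genus $g$ and exactly $\ell$ loops. For a finite set $H$, let $\rho$
be the graph which consists of one vertex of type $(g,\ell)$ with legs $H$. Let
$p: \M_{g+\ell,H} \to \M_{g+\ell}$ forget all marked points, and define
\[ \Theta := p^* \big( \ch_{2g-1}(\E) \, \kappa_{g-2+2\ell} \big). \]
For a stable graph $\Lambda$ of genus $g+\ell$ with legs $H$ and a subset
$H' \subset H$, set
\[ J(\Lambda,H') := \int_{\M_\Lambda} \xi_\Lambda^*
   \Big( \Theta \prod_{h \in H'} \psi_h \Big). \]
By a {\it rational tail} at a vertex $u$ we mean a tree of genus-0 vertices
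which is joined to the rest of the graph by a single edge ending at $u$.

\begin{lem} \label{lem:J}
{\rm (a)} If $J(\Lambda,H') \neq 0$, then $\Lambda$ has a vertex $u$ of genus
at least $g$ such that all legs at $u$ belong to $H'$ and there is no rational
tail at $u$.

{\rm (b)} $J(\rho,H) \neq 0$.
\end{lem}

{\bf Proof}:
Let $\Lambda_0$ be obtained from $\Lambda$ by deleting the legs and
stabilizing. Its vertices are among those of $\Lambda$. We have
$p \circ \xi_\Lambda = \xi_{\Lambda_0} \circ q$, where $q$ projects to the
factors of the surviving vertices $v$ and applies a forgetful map $q_v$ to each
of them. At a large vertex $u$, the half-edges forgotten by $q_u$ are exactly
the legs and the half-edges leading to rational tails.

The class $\xi_{\Lambda_0}^*(\ch_{2g-1}(\E) \, \kappa_{g-2+2\ell})$ is a sum of
exterior products. Each of them contains $\ch_{2g-1}(\E)$ at some vertex $u$,
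and vanishes unless $g(u) \geq g$. Its contribution to $J(\Lambda,H')$ is a
product of integrals over the vertices of $\Lambda$. The factor at $u$ has the
form
\[ \int_{\M_{g(u),H(u)}} q_u^* \alpha \prod_{h \in H' \cap H(u)} \psi_h . \]
This vanishes if $|H' \cap H(u)|$ is less than the relative dimension of $q_u$,
which is the number of forgotten half-edges. Every element of $H' \cap H(u)$ is
forgotten. Hence a nonzero contribution requires every forgotten half-edge at
$u$ to be a leg in $H'$. This proves (a).

For $\Lambda=\rho$, the map $q$ is the forgetful map to $\M_{g,2\ell}$. So (b)
follows from equations \eqref{eqn:dilaton} and \eqref{eqn:kappa}.
$\Box$

\medskip

A {\it star} is a graph $\tau$ for $M$ with a distinguished vertex $o$ of genus
$g+\ell$, such that every edge joins $o$ to a different vertex. Write
$M_\tau' := M_{\tau,\{o\}}$. Define a linear map
$\partial_\tau : S(M) \to S(M_\tau')$ by
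\[ \partial_\tau \Gamma := \sum_{\phi} \, (\Gamma \setminus u). \]
Here $\phi$ runs over the contractions $\Gamma \to \tau$ for which the preimage
of $o$ is a single vertex $u$ of type $(g,\ell)$. The graph
$\Gamma \setminus u$ consists of the preimages of the other vertices of $\tau$,
and it is a graph for $M_\tau'$ by means of $\phi$.

The next lemma realizes $\partial_\tau$ by an operation on cycle classes, for
graphs which satisfy the following condition:
\begin{quote}
$(*)$ \quad Every vertex has genus at most $g$, and every vertex of genus $g$
has at least $\ell$ loops.
\end{quote}

\begin{lem} \label{lem:D}
For every star $\tau$ there is a linear map $D_\tau: A^*(M) \to A^*(M_\tau')$
such that $D_\tau [\Gamma] = [\partial_\tau \Gamma]$ for all graphs $\Gamma$
satisfying $(*)$.
\end{lem}

{\bf Proof}:
Put $H=H(o)$, and let $L \subset H$ be the set of legs at $o$. We have
$\M_\tau = \M_{g+\ell,H} \times M_\tau'$. With ${\rm pr}$ denoting the
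projection to the second factor, define
\[ D_\tau(\alpha) := \frac{(-1)^{|H \setminus L|}}{J(\rho,H)} \,\,
   {\rm pr}_* \Big( \xi_\tau^* \alpha \cdot \Theta \prod_{h \in L} \psi_h \Big). \]
We compute $D_\tau[\Gamma]$ by equation \eqref{eqn:excess}. Let $G$ be a graph
in that sum. Let $\Lambda$ be the part of $G$ which is contracted to $o$,
regarded as a stable graph of genus $g+\ell$ with legs $H$. Every common edge
has exactly one half-edge in $H$. So after the product in \eqref{eqn:excess} is
expanded, each monomial contributes $J(\Lambda,H')$ times a class on $M_\tau'$,
where $H'$ consists of $L$ and some half-edges of common edges.

Suppose that $J(\Lambda,H') \neq 0$, and let $u$ be a vertex given by
Lemma~\ref{lem:J}(a). An edge of $G$ at $u$ is either an edge of $\Lambda$ or a
common edge. An edge of $\Lambda$ is contracted by $G \to \tau$, and hence not
by $G \to \Gamma$. Thus no edge at $u$ is contracted by $G \to \Gamma$, and the
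image of $u$ in $\Gamma$ has the same genus and the same loops as $u$. By
$(*)$, the vertex $u$ has genus $g$ and at least $\ell$ loops. These loops are
edges of $\Lambda$, because $\tau$ has no loops. Since $\Lambda$ has genus
$g+\ell$, there are exactly $\ell$ of them, and the rest of $\Lambda$ consists
of rational tails at $u$. By the choice of $u$ there are no such tails.
Therefore $\Lambda=\rho$ and $H'=H$.

It follows that all edges of $\tau$ are common, so $G \to \Gamma$ is an
isomorphism. Hence the graphs $G$ which contribute correspond bijectively to
the contractions $\phi$ in the definition of $\partial_\tau$. For each of them,
only the monomial $\prod_{h \in H \setminus L} (-\psi_h)$ survives, and its
contribution to $D_\tau[\Gamma]$ is $[\Gamma \setminus u]$.
$\Box$

\medskip

{\bf Proof of Theorem~\ref{thm:pure}}:
We prove \eqref{eqn:main} by induction on $\chi(M)$. If $\chi(M)=0$, then $M$
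is the empty product and $K(M)=0$. Two properties of $I$ are immediate from its
definition.
\begin{itemize}
\item[(i)] If $U$ consists of large vertices, then $\gl_{\tau,U}$ maps
$I(M_{\tau,U})$ into $I(M)$.
\item[(ii)] For $g \geq 2$ and $\ell \geq 0$, the subspace $I(M)$ is
homogeneous for the grading of $S(M)$ by the number of vertices of type
$(g,\ell)$. Indeed, all terms of a generator of $I(M)$ have the same large
vertices with the same loops.
\end{itemize}

Let $P \in K(M)$. We use a second induction on the number of graphs which occur
in $P$. If none of them has a large vertex, then $P \in I(M)$. Otherwise let
$g \geq 2$ be the largest genus of a vertex in these graphs, and let $\ell$ be
the least number of loops at a vertex of genus $g$. Then all graphs in $P$
satisfy $(*)$. By Lemma~\ref{lem:D}, $\partial_\tau P$ is a relation for every
star $\tau$. Since $\chi(M_\tau') < \chi(M)$, we have
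$\partial_\tau P \in I(M_\tau')$.

Let $\hat\tau$ be obtained from $\tau$ by replacing $o$ with a vertex $\hat o$
of type $(g,\ell)$. Each term of $\partial_\tau \Gamma$ is sent back to
$\Gamma$ by $\gl_{\hat\tau,\{\hat o\}}$. A vertex $u$ of $\Gamma$ of type
$(g,\ell)$ determines a star up to isomorphism: contract the loops at $u$ and
all edges which do not meet $u$. The vertex $u$ occurs in
$\partial_\tau \Gamma$ only for this star, and there it occurs
$|{\rm Aut}(\tau,o)|$ times. Write $P=\sum_k P_k$, where the graphs in $P_k$
have exactly $k$ vertices of type $(g,\ell)$. Summing over isomorphism classes
of stars, we obtain the Euler identity
\[ \sum_{(\tau,o)} \frac{1}{|{\rm Aut}(\tau,o)|} \,
   \gl_{\hat\tau,\{\hat o\}} (\partial_\tau P) \, = \, \sum_k k \, P_k . \]
The left side belongs to $I(M)$ by (i). So $P_k \in I(M)$ for all $k \geq 1$ by
(ii). Consequently $P_0$ is a relation. It involves fewer graphs than $P$, and
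hence also belongs to $I(M)$.
$\Box$

\medskip

{\bf Proof of Corollary~\ref{cor:free}}:
By \eqref{eqn:main} it suffices to consider a generator $\gl_{\tau,U} P$ of
$I(M)$. Its tensor is a contraction of $\Phi_P$ with derivatives of $F_{g(u)}$
for $u \in U$. The tensor $\Phi_P$ involves only $F_0$ and $F_1$, and it is
zero. So the contraction vanishes whatever functions are placed at the vertices
in $U$.
$\Box$

\section{The level of descendant}
\label{sec:level}

Fix $g \geq 2$. For a partition $\pi$ of the set of marked points into nonempty
blocks, let $\tau_\pi$ be the following tree. It has a central vertex of genus
$g$. A block with one element is a leg at the center. A block $B$ with
$|B| \geq 2$ is the set of legs of a genus-0 vertex adjacent to the center. The
half-edges at the center are indexed by the blocks, so that
\[ \M_{\tau_\pi} = \M_{g,\pi} \times Y_\pi, \qquad
   Y_\pi := \prod_{B \in \pi, \, |B| \geq 2} \M_{0,|B|+1}. \]
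We write $\xi_\pi$ for the gluing map and define
\[ {\cal T}_{g,n} := \bigoplus_\pi \,
   \Q[\psi_B \, (B \in \pi), \, \kappa_1, \kappa_2, \ldots] \otimes A^*(Y_\pi), \]
where the first factor is a free polynomial ring. The Chow ring of $Y_\pi$
equals its cohomology ring (cf. \cite{Ke}), so $A^*(Y_\pi)$ satisfies
Poincar\'e duality.

A decorated graph for $\M_{g,n}$ with a vertex of genus $g$ is a tree whose
other vertices have genus 0. It determines a partition $\pi$, a monomial at the
genus-$g$ vertex, and a class on $Y_\pi$. Adding up these terms of a
tautological relation $P$, we get its {\it top part}
$\tp(P) \in {\cal T}_{g,n}$. In this language, $P$ is essential if $\tp(P)$ is
nonzero and contains no $\kappa$ classes, and its level is the degree of
$\tp(P)$ in the variables $\psi_B$.

\medskip

{\bf Proof of the lower bound in Theorem~\ref{thm:level}}:
Suppose that $P$ is an essential relation of level $d$ with $2d \leq g-2$. Fix
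a partition $\pi$, a class $y \in A^*(Y_\pi)$, and a monomial
$\psi^i = \prod_B \psi_B^{i_B}$ of degree $|i| \leq g-2-d$. Put $r=g-2-d-|i|$
and
\[ \omega := \Big( \lambda_g \lambda_{g-1} \, \kappa_r \, \psi^i
   \prod_{|B|=1} \psi_B \Big) \times y \,\, \in \, A^*(\M_{\tau_\pi}). \]
We pull $P$ back by $\xi_\pi$ and integrate against $\omega$. The terms without
a vertex of genus $g$ give zero because of the factor $\lambda_g\lambda_{g-1}$.
It remains to consider terms $\xi_{\pi' *}(f \times x)$, where $f$ is a
monomial in $\psi$ classes of degree at most $d$ and $x \in A^*(Y_{\pi'})$.

Apply equation \eqref{eqn:excess} to such a term. Each graph $G$ with a nonzero
contribution has a vertex $u$ of genus $g$, which lies over the centers of both
$\tau_\pi$ and $\tau_{\pi'}$. For the integral at $u$ to be nonzero, the class
multiplying $\lambda_g\lambda_{g-1}$ there must have degree $g-2+|H(u)|$. The
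monomial $f$ supplies degree at most $d$, and $\kappa_r \psi^i$ supplies at
most $g-2-d$. The remaining factors are the excess classes and the classes
$\psi_B$ with $|B|=1$. They supply at most one $\psi$ class for each half-edge
at $u$, and only for half-edges which are legs or belong to common edges.

Hence $\deg f = d$ and all edges at $u$ are common. The vertex $u$ is then the
whole preimage of each center. This forces $\pi'=\pi$ and $G=\tau_\pi$. Up to a
sign depending only on $\pi$, the contribution is
\[ \int_{\M_{g,\pi}} \lambda_g \lambda_{g-1} \, \kappa_r \, \psi^i f
   \prod_{B \in \pi} \psi_B \,\, \cdot \int_{Y_\pi} x \, y . \]

Let $f_{\pi,y}$ be the polynomial obtained by taking the part of $\tp(P)$ of
degree $d$ in the summand $\pi$, and pairing its second factor with $y$. Define
a linear functional on polynomials by
\[ {\cal L} \Big( \prod_B \psi_B^{k_B} \Big) := \prod_B \frac{1}{(2k_B+1)!!} . \]
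By equation \eqref{eqn:socle}, we have shown that
${\cal L}(\psi^i f_{\pi,y})=0$ whenever $|i| \leq g-2-d$. This includes all $i$
with $|i| \leq d$. So $f_{\pi,y}=0$ by Lemma~\ref{lem:bessel} in the appendix.
Since $\pi$ and $y$ are arbitrary, $\tp(P)$ has no part of degree $d$. This is
a contradiction.
$\Box$

\medskip

For the upper bound we need two lemmas. The first is a direct consequence of
Pixton's relations, which were proved in cohomology in \cite[Theorem 1]{PPZ}
and in the Chow ring in \cite{J}. We use only the following part of that
result. There are power series
\[ B_0(z) = 1-60z+\cdots, \qquad B_1(z) = 1+84z+\cdots, \]
and a series ${\cal K} = 1+\cdots$ in the $\kappa$ classes, with the following
property. If $a_1, \ldots, a_m \in \{0,1\}$ and $3p-(g-1)-\sum a_j$ is positive
and even, then there is a tautological relation of degree $p$ on $\M_{g,m}$
whose part on the graph without edges is the degree $p$ part of
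${\cal K} \prod_j B_{a_j}(\psi_j)$.

\begin{lem} \label{lem:pixton}
Let $p=\lfloor g/2 \rfloor+1$. There is a tautological relation of degree $p$
on $\M_{g,2p}$ whose part on the graph without edges is
\[ f_g := \big( \psi_1+(-1)^g \psi_2 \big) \prod_{j=2}^{p} (\psi_{2j-1}-\psi_{2j}). \]
\end{lem}

{\bf Proof}:
Set
\begin{eqnarray*}
W_-(x,y) &:=& B_1(x)B_0(y)-B_0(x)B_1(y) \,\, = \,\, 144 \, (x-y)+\cdots, \\
W_+(x,y) &:=& B_1(x)B_1(y)-B_0(x)B_0(y) \,\, = \,\, 144 \, (x+y)+\cdots.
\end{eqnarray*}
Consider
\[ {\cal K} \, W_\pm(\psi_1,\psi_2) \prod_{j=2}^p W_-(\psi_{2j-1},\psi_{2j}), \]
with the sign $(-1)^g$ in the first factor. Its degree $p$ part is $144^p f_g$.
Expand it as a linear combination of the series
${\cal K}\prod_j B_{a_j}(\psi_j)$. If $g=2p-1$, then $\sum a_j=p$ in every
term, and $3p-(g-1)-\sum a_j=2$. If $g=2p-2$, then $\sum a_j = p \pm 1$, and
$3p-(g-1)-\sum a_j$ is 2 or 4. So Pixton's relations apply to every term.
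$\Box$

\medskip

The other terms of this relation may have $\kappa$ classes at a vertex of genus
$g$. We remove those terms by adding marked points. Let $C$ be a set of marked
points, $E$ a finite set of new labels, and $\phi: E \to C$ a map. Let
$\sigma_\phi$ be the operation which glues, at each $j \in C$ with
$\phi^{-1}(j) \neq \emptyset$, a trivalent tree of genus-0 vertices whose free
legs are $j$ and the elements of $\phi^{-1}(j)$. On classes, $\sigma_\phi$ is a
push-forward. It does not depend on the choice of trees, because all points of
$\M_{0,k}$ have the same class.

\begin{lem} \label{lem:separate}
If $|C| \geq 2$ and $E$ is large enough, there are rational numbers $c_\phi$,
not all zero, such that $V_C := \sum_{\phi: E \to C} c_\phi \, \sigma_\phi$ is
zero as a map
\[ A^*(\M_{0,C \cup \{\bullet\}}) \longrightarrow A^*(\M_{0,C \cup E \cup \{\bullet\}}). \]
\end{lem}

{\bf Proof}:
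Put $s=|C|$ and $e=|E|$. The image of each $\sigma_\phi$ is spanned by cycles
of dimension $k \leq s-2$. By Poincar\'e duality, the space of $k$-dimensional
classes on $\M_{0,s+e+1}$ has the same dimension as the space of classes of
codimension $k$. The latter is spanned by stable trees with $k+1$ vertices. For
fixed $s$, the number of such trees is $O((k+1)^e)$. Hence all $\sigma_\phi$
lie in a space of linear maps of dimension $O((s-1)^e)$. There are $s^e$ maps
$\phi$, so the $\sigma_\phi$ are linearly dependent for large $e$.
$\Box$

\medskip

{\bf Proof of the upper bound in Theorem~\ref{thm:level}}:
Let $P$ be the relation of Lemma~\ref{lem:pixton}. For each
$C \subset \{1,\ldots,2p\}$ with $|C| \geq 2$, choose $V_C$ as in
Lemma~\ref{lem:separate}, using pairwise disjoint sets $E_C$. Let $V$ be the
composition of all the $V_C$, applied to decorated graphs of genus $g$. Then
$VP$ is a tautological relation.

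Each $\sigma_\phi$ also acts on top parts. It enlarges the blocks, keeps the
polynomial at the center, and pushes forward the class on $Y_\pi$. A block with
one element which is enlarged receives the class of a point. We have
$\tp(\sigma_\phi P)=\sigma_\phi \tp(P)$. On top parts the operators $V_C$
commute, because $\sigma_\phi \sigma_{\phi'}$ and $\sigma_{\phi'} \sigma_\phi$
attach trivalent trees with the same sets of legs. If $\pi$ has a block $C$
with $|C| \geq 2$, then $V_C$ annihilates the summand of ${\cal T}_{g,2p}$
indexed by $\pi$, and therefore so does $V$. It follows that
\[ \tp(VP) = V f_g . \]
Different collections of maps $\phi_C: E_C \to C$ produce different partitions,
since the block containing $j$ is $\{j\} \cup \bigcup_C \phi_C^{-1}(j)$. So no
cancellation occurs in $V f_g$. It is nonzero, contains no $\kappa$ classes,
and has degree $p$ in the $\psi$ classes. After the genus-0 relations are
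applied, $VP$ is an essential relation of level $\lfloor g/2 \rfloor+1$.
$\Box$

\medskip

{\bf Remark}:
The classes $\Theta$ and $\omega$ are tautological. By the projection formula
and equation \eqref{eqn:excess}, the maps $D_\tau$ and $\gl_{\tau,U}$ preserve
the property of pairing to zero with all tautological classes. On a product,
tautological classes here mean exterior products of tautological classes. Thus
the proofs of Theorem~\ref{thm:pure} and of the lower bound in
Theorem~\ref{thm:level} also apply if a relation is only required to have this
weaker property.
$\Box$

\section{Comparison with known universal equations}
\label{sec:compare}

The WDVV equation and Getzler's equation have no descendants, in agreement with
the value of $\lfloor g/2 \rfloor$ for $g=0,1$. In genus 2, the equations in
\cite{Ge2} have level 2, and the relation of Belorousski and Pandharipande
\cite{BP} has level 1. So Theorem~\ref{thm:level} gives $d(2)=1$. Kimura and
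Liu \cite{KL2} found a further genus-2 equation of level 1, which comes from a
relation on $\M_{3,2}$. This example shows that relations of larger arithmetic
genus can give new equations for a potential of lower genus. It is the reason
why Theorem~\ref{thm:pure} has to treat all graphs, and not only trees. By
Corollary~\ref{cor:free}, no equation for $F_2$ obtained in this way can be
free of descendants.

The genus-3 equations in \cite{KL1} and \cite{KL2} have level 3. In general,
monomials of degree $g$ in the $\psi$ classes vanish on ${\cal M}_{g,n}$ by
\cite{Io}. The resulting recursion relations, which have level $g$, are studied
in \cite{CJWZ} and \cite{JW}. Relations of degree $g-1$ among $\psi$ classes on
${\cal M}_{g,n}$ follow from \cite{BSZ}. Theorem~\ref{thm:level} shows that the
true threshold is about half as large. Lower bounds from homological stability,
such as the absence of relations among $\kappa$ classes on ${\cal M}_g$ in
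degree at most $g/3$ (cf. \cite{F}), concern classes of small codimension. In
our two theorems the codimension is unrestricted.

Theorem~\ref{thm:pure} does not say that the WDVV relation and Getzler's
relation generate all pure relations. That statement is false in cohomology.
Canning, Kong, Pandharipande, Petersen, Pixton, and Schmitt \cite{CKPPPS}
recently found a pure relation on $\M_{2,14}$ which is not in the span of
Pixton's relations. All vertices in their relation have genus 0.
Theorem~\ref{thm:pure} shows that, in any genus, new pure relations can arise
only among graphs whose vertices have genus 0 or 1. Its proof does not assume
that any list of tautological relations is complete.

Some ingredients of our proofs have appeared in other forms. The pairing with
$\lambda_g\lambda_{g-1}$ is due to Faber \cite{F}. Tavakol \cite{Ta} used the
block triangular shape of this pairing on spaces of curves with rational tails.
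Operators which take relations to relations on moduli of disconnected curves
are central in Lee's work \cite{Le}. Lee's operators cut or create an edge,
while $\partial_\tau$ removes a vertex.

\medskip

{\bf Remark}:
We do not determine which of the two values in Theorem~\ref{thm:level} is taken
by $d(g)$ for $g \geq 3$. In the relation which gives the upper bound, the
terms without a vertex of genus $g$ have decorations of degree at most
$\lfloor g/2 \rfloor$, but these may include $\kappa$ classes. Also, the lower
bound concerns vertices of genus $g$ in relations on $\M_{g,n}$. For such
vertices in relations of larger arithmetic genus, we have treated only the case
without descendants, which is Theorem~\ref{thm:pure}.
$\Box$

\appendix

\section{A nondegenerate bilinear form}

The following fact was used in Section~\ref{sec:level}. The polynomials in its
proof are generalized Bessel polynomials (cf. \cite{KF}).

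\begin{lem} \label{lem:bessel}
Let ${\cal L}$ be the linear functional on $\Q[x_1,\ldots,x_m]$ which sends
$\prod x_j^{k_j}$ to $\prod 1/(2k_j+1)!!$. For every $d \geq 0$, the bilinear
form $(f,f') \mapsto {\cal L}(ff')$ is nondegenerate on the polynomials of
degree at most $d$.
\end{lem}

{\bf Proof}:
First let $m=1$. With $(-1)!!=1$, put
\[ b_k(x) := \sum_{j=0}^k (-1)^j \binom{k}{j} (2k+2j-1)!! \, x^j . \]
This polynomial has degree $k$, and
\[ {\cal L}(x^i b_k) = \sum_{j=0}^k (-1)^j \binom{k}{j}
   \frac{(2k+2j-1)!!}{(2i+2j+1)!!} . \]
For $i<k$, the fraction is a polynomial in $j$ of degree $k-1-i<k$, so the sum
is zero. For $i=k$, the sum equals
\[ \sum_{j=0}^k \binom{k}{j} \frac{(-1)^j}{2k+2j+1}
   = \int_0^1 t^{2k}(1-t^2)^k \, dt \, > \, 0. \]
Hence the $b_k$ are pairwise orthogonal and ${\cal L}(b_k^2) \neq 0$. For
general $m$, the products $\prod_j b_{k_j}(x_j)$ with $\sum k_j \leq d$ form an
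orthogonal basis of the polynomials of degree at most $d$, and each of them
pairs nontrivially with itself.
$\Box$

\end{document}
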